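\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mr}{Main Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\comp}{(M,\omega,T,\Phi)}
\DeclareMathOperator{\Hess}{Hess}

\title[Positive monotone spaces of complexity one and two]{On positive monotone spaces of complexity one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

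\begin{abstract}
We prove that every closed positive monotone complexity one space is equivariantly symplectomorphic to a smooth Fano variety. We also prove that closed positive monotone complexity two spaces of any dimension are simply connected and have Todd genus one. Both statements strengthen a theorem of Sabatini and Sepe.
\end{abstract}

\maketitle

\section{Introduction}

A smooth Fano variety carries a K\"ahler form that represents its first Chern class, and one may ask how much of its geometry follows from this purely symplectic condition. We answer the question in the presence of a Hamiltonian torus action of complexity one, and give a partial answer in complexity two.

\begin{definition}
A closed symplectic manifold $(M,\omega)$ is {\em positive monotone} if its first Chern class $c_1$ is a positive multiple of $[\omega]$.
\end{definition}

\begin{definition}
A {\em Hamiltonian $T$-space} $\comp$ is a connected symplectic manifold with an effective Hamiltonian action of a compact torus $T$ and a moment map $\Phi$. It is a {\em complexity $k$ space} if $\frac12\dim M-\dim T=k$.
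\end{definition}

From dimension twelve on, positive monotone manifolds need not be simply connected \cite{fp_hyp}. On the other hand, Fine and Panov \cite{fp} conjecture that a six-dimensional one with a non-trivial Hamiltonian circle action is diffeomorphic to a Fano threefold. Sabatini and Sepe \cite{ss} show that closed positive monotone complexity one spaces share three properties with Fano varieties of complexity one: they are simply connected, their Todd genus is one, and their odd Betti numbers vanish. We show that these spaces {\em are} Fano varieties, and that the first two properties survive with one circle less.

\begin{mr}
Let $\comp$ be a closed positive monotone Hamiltonian $T$-space.
\begin{enumerate}[label={\rm(\Alph*)},leftmargin=*]
\item If the complexity is one, then $M$ has a $T$-invariant integrable complex structure $J$ compatible with $\omega$. Hence $(M,J)$ is a smooth Fano variety, and the action extends to a holomorphic action of the complexified torus.
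\item If the complexity is two, then $M$ is simply connected and its Todd genus is one.
\end{enumerate}
\end{mr}

Smooth Fano varieties of a given dimension form finitely many deformation families \cite{kmm}. Part (A) and Moser's theorem therefore give the following.

\begin{corollary}
The Fine--Panov conjecture holds for six-manifolds with an effective Hamiltonian $T^2$-action. In each dimension, only finitely many closed connected symplectic manifolds with $c_1=[\omega]$, up to symplectomorphism, admit a Hamiltonian torus action of complexity one.
\end{corollary}

Part (A) is known in dimension four \cite{karshon}. The closest earlier result is due to Charton, Sabatini and Sepe \cite{css}, who prove it for {\em tall} spaces, i.e., when no reduced space is a point. They use the Karshon--Tolman classification of tall spaces, and show that the action then extends to a toric one. Thus their theorem does not reach any non-toric manifold, such as the quadric or the flag threefold. Charton and Kessler \cite{ck} prove that positive monotone Hamiltonian GKM six-manifolds are diffeomorphic to Fano threefolds. Konstantis, Sabatini and Zoller \cite{ksz} obtain finitely many cobordism classes of positive monotone GKM$_3$ spaces of given dimension and Euler characteristic. Part (B) is a theorem of Lindsay and Panov \cite{lp} in dimension six; to our knowledge it is new in all higher dimensions.

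\begin{rmk}
The following examples limit possible generalizations.
\begin{itemize}[leftmargin=*]
\item In (A), monotonicity cannot be relaxed to the positivity condition of \cite{ss}, which asks that $c_1$ be positive on fixed surfaces. Tolman's complexity one space without invariant K\"ahler structure \cite{tolman} has isolated fixed points.
\item In (B), odd Betti numbers need not vanish. The blow-up of $\PP^3$ along a plane cubic is Fano, has a circle action, and has $b_3=2$.
\item The theorem of \cite{ss} also holds if $c_1$ is only positive on the $J$-holomorphic curves of an invariant compatible $J$. Part (B) fails under that hypothesis, as one sees from the product of $\PP^1$ with a complex $2$-torus containing no curves.
\end{itemize}
We do not decide whether (A) holds in complexity two, which would imply the Fine--Panov conjecture. Nor do we decide whether (B) holds in complexities three to five. Taking products with $\PP^1$, complexity three would cover all positive monotone six-manifolds, while (B) fails from complexity six on by \cite{fp_hyp}.
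\end{rmk}

To prove (A) we construct $J$ directly, with no classification. A Fano variety of complexity one has an invariant rational map to $\PP^1$, and we build this map first. Monotonicity allows every exceptional orbit to slide through exceptional orbits to the zero level of $\Phi$. This lets us make the map locally constant on the set of such orbits. Local K\"ahler structures for which the map is meromorphic differ by Hessians, and they can be glued because a cohomology group vanishes. To prove (B) we show that a reduced space near the zero level behaves like a weak log del Pezzo surface, so that its resolution is rational.

Several ingredients come from elsewhere. The local models and their monomials are those of Karshon and Tolman \cite{kt1}. In the tall case, Lemmas \ref{lem:star} and \ref{lem:straighten} amount to triviality of the painting of \cite{kt2}, which is proved by other means in \cite{css}. Charton, Kessler and Tolman ask whether trivial paintings yield invariant K\"ahler structures; see \cite{yliu} for work on this question. The shears of Section \ref{sec:basic} are complex-time flows of functions of the moment map, familiar from toric geometry (see \cite{kmn}), and our gluing resembles the Haefliger--Salem argument in \cite[Section 4]{kt1}. The idea of applying Seiberg--Witten theory to resolved reduced spaces is due to Lindsay and Panov \cite{lp}.

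Section \ref{sec:basic} collects general facts. Section \ref{sec:local} studies complexity one spaces near their singular orbits, and Section \ref{sec:kahler} gives a criterion for such a space to be K\"ahler; neither uses monotonicity. The Main Result is proved in Section \ref{sec:proof}.

\section{Basic properties of closed Hamiltonian $T$-spaces}\label{sec:basic}

Throughout, $\comp$ is closed, $\dim M=2n$ and $\Delta=\Phi(M)$. We fix an inner product and an orthonormal basis of $\ft=\mathrm{Lie}(T)$. The corresponding vector fields $X_a$ and components $\Phi_a$ satisfy $\iota_{X_a}\omega=-d\Phi_a$. A function $u$ has {\em weight} $\chi\in\ft^*$ if $u(t\cdot m)=t^\chi u(m)$, where $(\exp\eta)^\chi=e^{i\langle\chi,\eta\rangle}$.

We use the following standard results. See \cite[Section 2]{kt1} for the first two and \cite{li} for the third.

\begin{theorem}\label{thm:standard}
\mbox{}
\begin{enumerate}[leftmargin=*]
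\item Let $O$ be an orbit with stabilizer $H$ and symplectic slice $V$. Choose unitary coordinates $z_j$ on $V$ in which $H$ acts diagonally, with weights $\alpha_j\in\fh^*$. A neighborhood of $O$ is isomorphic to a neighborhood of $\{[t,0,0]\}$ in the model $T\times_HV\times\fh^0$, with
\begin{equation}\label{eq:model}
\Phi[t,z,\nu]=\Phi(O)+\tfrac12\sum_j|z_j|^2\alpha_j+\nu\ \in\ \fh^*\oplus\fh^0=\ft^*.
\end{equation}
\item The set $\Delta$ is a convex polytope, and $\Phi:M\to\Delta$ is open and has connected fibers.
\item For each $x\in\Delta$, the reduced space $M_x=\Phi^{-1}(x)/T$ satisfies $\pi_1(M_x)\cong\pi_1(M)$.
\end{enumerate}
\end{theorem}

A function on an open subset of $\Delta$, or of its product with a manifold, is {\em smooth} if it has local smooth extensions. Since $\Delta$ is convex, Whitney's extension theorem shows that a function on the interior extends smoothly to a boundary point once each of its derivatives is bounded on a fixed neighborhood of that point.

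Suppose that $M$ is positive monotone. The kernel of $H^2_T(M;\R)\to H^2(M;\R)$ is $\ft^*$. So we may rescale $\omega$ and translate $\Phi$ until the equivariant class of $(\omega,\Phi)$ equals $2\pi c_1^T(M)$, and we then call the space {\em normalized}. Restricting both classes to an orbit gives the weight sum formula (cf.\ \cite{css}):
\begin{equation}\label{eq:sum}
\Phi(O)|_\fh=-\sum_j\alpha_j .
\end{equation}
For $\eta\neq0$, apply this at a fixed point where $\langle\Phi,\eta\rangle$ is minimal. It shows that the minimum is negative, so $0$ lies in the interior of $\Delta$.

Next we describe a way to modify complex structures. Extend the Poisson bracket, normalized by $\{\Phi_a,u\}=X_au$, bilinearly to complex covectors, and set
\[
b(\theta)=i\{\theta,\bar\theta\},\qquad \beta(\theta)=(\theta(X_a))_a .
\]
An integrable complex structure compatible with $\omega$ is determined by its bundle $\Lambda$ of $(1,0)$-forms. The bundles that arise are exactly the rank $n$ subbundles of $T^*M\otimes\C$ that are locally spanned by exact forms, on which the bracket vanishes, and on which $b$ is positive definite. For a complex symmetric matrix $A$, define the {\em shear}
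\[
S_A\theta=\theta+\sum_{a,c}A_{ac}\,\theta(X_a)\,d\Phi_c .
\]
We write $S_{-iR}$ when $A$ is $-iR$ times the identity.

\begin{lemma}\label{lem:shear}
Shears preserve $\beta$ and the bracket, and $S_AS_{A'}=S_{A+A'}$. If $\beta(\theta)=0$, then $S_A\theta=\theta$, and adding a combination of the $d\Phi_a$ to $\theta$ does not change $b(\theta)$.

Let $\Lambda$ be a subbundle over a compact set such that $b(\theta)>0$ for all non-zero $\theta\in\Lambda$ with $\beta(\theta)=0$. Then $b$ is positive definite on $S_{-iR}\Lambda$ for all large $R$.
\end{lemma}

\begin{proof}
The first assertions follow from $\{d\Phi_a,\theta\}=\theta(X_a)$ and $d\Phi_c(X_a)=0$. So does the identity $b(S_{-iR}\theta)=b(\theta)+2R|\beta(\theta)|^2$, which gives the last assertion because the unit sphere bundle of $\Lambda$ is compact.
\end{proof}

If $w=(w_j)$ is a tuple of functions with weights $\chi_j$, and $g$ is an invariant function with values in $\ft\otimes\C$, we write $e^{ig}w=(e^{i\langle\chi_j,g\rangle}w_j)_j$. Then
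\begin{equation}\label{eq:gauge}
d(e^{ig}w)_j=e^{i\langle\chi_j,g\rangle}\Big(dw_j+\sum_a dw_j(X_a)\,dg_a\Big).
\end{equation}

\section{Some local properties of complexity one spaces}\label{sec:local}

In this section and the next, the complexity is one.

\subsection{Orbits}
Let $O$ be an orbit and $r=\dim H$. Then $V=\C^{r+1}$, and $H$ is a closed subgroup of $(S^1)^{r+1}$ of codimension one. So $H$ is the kernel of a character $z^\xi=\prod_{j=0}^rz_j^{\xi_j}$, and $\sum\xi_j\alpha_j=0$ is, up to scale, the only linear relation among the weights. Let $d_+$ be the sum of the positive exponents $\xi_j$, and $-d_-$ the sum of the negative ones. We choose the sign of $\xi$ so that $d_+\geq d_-$.

\begin{definition}
The orbit $O$ is {\em regular} if $(d_+,d_-)=(1,0)$, {\em exceptional} if $d_+\geq2$ and $d_-=0$, and {\em short} if $d_-\geq1$. It is {\em singular} if it is exceptional or short. The union of the short orbits is $M_\sh$, and $\Delta_\sh=\Phi(M_\sh)$.
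\end{definition}

The following facts are read off from the model (cf.\ \cite{kt1}).
\begin{enumerate}[label=(O\arabic*),leftmargin=*]
\item The orbit of $[t,z,\nu]$ is singular exactly when $\sum_{z_j=0}|\xi_j|\geq2$. Its exponents are then, up to a common sign, the $\xi_j$ with $z_j=0$. In particular, the singular orbits form a closed set, and so do the short ones.
\item If $O$ is regular, say $\xi=(1,0,\dots,0)$, then $(\Phi,z_0)$ identifies a neighborhood of $O$ in $M/T$ with an open subset of $\Delta\times\C$. By \cite{schwarz}, invariant smooth functions correspond to smooth functions.
\item If $O$ is singular, the characters of $H$ on $V$ are non-trivial. They are distinct unless $d_+=d_-=1$, in which case only the two with $\xi_j\neq0$ coincide.
\item If $O$ is short, the $\alpha_j$ lie in an open half-space. Hence $O$ is a whole fiber of $\Phi$ and $\Phi(O)\in\partial\Delta$.
\item In the variables $|z_j|^2$, a fiber of \eqref{eq:model} other than a short orbit is a half-line or a segment in the direction $\xi$, along which $|z^\xi|$ increases from $0$ to $\infty$. Thus $z^\xi$ maps its quotient by $T$ homeomorphically onto $\C$ if $d_-=0$, and onto $\PP^1$ if $d_-\geq 1$.
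\end{enumerate}

\subsection{Charts and monomials}

\begin{definition}
A {\em chart} is an open embedding $w:U\to\C^n$ of an invariant open set, such that each $w_j$ has a weight $\chi_j$ and $\omega$ is K\"ahler for the induced complex structure. By effectiveness the $\chi_j$ generate the weight lattice, so their integral relations are the multiples of one vector $\rho\in\Z^n$. We call the invariant function $P=w^\rho$, for either sign of $\rho$, a {\em monomial}.
\end{definition}

The rule (O1) holds with $(w,\rho)$ in place of $(z,\xi)$. Hence $U\cap M_\sh$ is the indeterminacy locus of $P$, an analytic set of codimension two, and $P$ is a map $U\smallsetminus M_\sh\to\PP^1$. At an exceptional orbit $P$ equals $0$ or $\infty$. At a regular orbit $dP$ is non-zero, complex linear, $H$-invariant and zero along the orbit, so it is non-zero on the line $V^H$. Thus at regular orbits $(\Phi,P)$ is a local diffeomorphism from $M/T$ to $\Delta\times\PP^1$ that preserves the orientation of the reduced spaces.

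The next lemma is our source of monomials.

\begin{lemma}\label{lem:parameters}
Let $w^y$ be charts with fixed weights on a neighborhood of an orbit $O$, depending smoothly on $y\in\ft^*$ near $x=\Phi(O)$. Let $P^y$ be their monomials. Then $m\mapsto P^{\Phi(m)}(m)$ is a monomial near $O$.
\end{lemma}

\begin{proof}
Since $O$ is isotropic, $\omega$ has an invariant primitive $\lambda$ near $O$, and $d(\lambda(X_a))=d\Phi_a$. In each chart $\lambda^{0,1}$ is $\bar\partial$-closed. Apply the Dolbeault lemma with parameters on a product of discs and annuli around $w^x(O)$, and average over $T$. This gives
\[
\lambda=dv^y+\sum_jp_j^y\,dw_j^y,
\]
where $v^y$ is invariant, $p^y_j$ has weight $-\chi_j$, and both are smooth in $y$. Substitute $y=\Phi$ in all these functions and drop the superscript. By the chain rule,
\[
\lambda=dv+\sum_jp_j\,dw_j+\sum_a\gamma_a\,d\Phi_a
\]
with $\gamma_a$ smooth and invariant. In particular $\sum_jp_j\,dw_j(X_a)=\lambda(X_a)$.

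Put $g_a=-\gamma_a-iR\Phi_a$, $w'=e^{ig}w$ and $p'_j=e^{-i\langle\chi_j,g\rangle}p_j$. By \eqref{eq:gauge}, $\sum p'_j\,dw'_j=\sum p_j\,dw_j+\sum\lambda(X_a)\,dg_a$. Therefore
\[
\sum_jdp'_j\wedge dw'_j=\omega+\sum_ad\Phi_a\wedge d(g_a+\gamma_a)=\omega .
\]
So the $dw'_j$ span a rank $n$ bundle $\Lambda_R=S_{-iR}\Lambda_0$ on which the bracket vanishes.

Let $\theta\in\Lambda_0$ be a non-zero covector at a point of $O$ with $\beta(\theta)=0$. By \eqref{eq:gauge} it has the form $\sum c_j\,dw_j$, which differs from $\sum c_j\,dw^x_j$ by a combination of the $d\Phi_a$. Hence $b(\theta)>0$. By Lemma \ref{lem:shear}, $b$ is positive definite on $\Lambda_R$ near $O$ for large $R$. Then $w'$ is a local diffeomorphism that is injective on $O$, and so is a chart near $O$. Finally, $(w')^\rho=w^\rho$.
\end{proof}

A {\em slice chart} is an $H$-equivariant open embedding $u$ of a neighborhood of $0\in V$ into $V$, such that the symplectic form of $V$ is K\"ahler for the pulled back complex structure.

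\begin{lemma}\label{lem:slice}
If $u$ is a slice chart at an orbit $O$, then $u(z)^\xi$ is a monomial near $O$. If $O$ is singular, the monomials near $O$ are, up to inversion, exactly the functions
\[
[t,z,\nu]\longmapsto u^\nu(z)^\xi,
\]
where $u^\nu$ is a smooth family of slice charts.
\end{lemma}

\begin{proof}
Extend the characters of $H$ on $V$ to characters $\chi_0,\dots,\chi_r$ of $T$. Let $\chi_{r+1},\dots,\chi_{n-1}$ be a basis of the characters of $T/H$. Set $u_j=1$ for $j>r$, and
\[
w_j[t,z,\nu]=t^{\chi_j}e^{(\chi_j,\nu)}u_j(z).
\]
The model is locally the product of $V$ and $T^*\fh^\perp$, and $w$ is a chart for a product K\"ahler structure. Its monomial is $u^\xi$. Since $\nu$ is a function of $\Phi$, Lemma \ref{lem:parameters} extends this to families.

Conversely, let $w$ be a chart around a singular orbit. Exactly $r+1$ coordinates vanish on $O$, say $w_0,\dots,w_r$, and they can be ordered to have the same $H$-characters as $z_0,\dots,z_r$. The weights of the others form a basis of the characters of $T/H$. So near $[1,0,0]$ there is an $H$-invariant holomorphic function $g$ with values in $\fh^\perp\otimes\C$ such that $e^{i\langle\chi_j,g\rangle}w_j=1$ for $j>r$. The functions $u_j=e^{i\langle\chi_j,g\rangle}w_j$, $j\le r$, are holomorphic coordinates on the local quotient by $\fh^\perp\otimes\C$, and $u^\xi=w^{\pm\rho}$. They therefore give holomorphic coordinates $u^\nu$ on the local K\"ahler reduction by $\fh^\perp$ at level $\nu$, which is $V$.
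\end{proof}

Let $O$ be singular and $P=(u^\nu)^\xi$. By (O3), $u^\nu(0)=0$. Hence
\begin{equation}\label{eq:scale}
u^{\nu,s}(z)=s^{-1}u^\nu(sz),\qquad P_s=(u^{\nu,s})^\xi,\qquad 0\le s\le1,
\end{equation}
are smooth families of slice charts and of monomials, and $u^{\nu,0}$ is linear. Let $J_\nu$ be the $H$-invariant compatible complex structure on $V$ defined by $u^{\nu,0}$.

\begin{rmk}\label{rmk:unique}
A symplectic representation of $H$ whose weights are all positive on some $\eta\in\fh$ has only one invariant compatible complex structure, namely $\eta(-\eta^2)^{-1/2}$. So $J_\nu$ is the standard structure if $O$ is short. Whenever $J_\nu$ is standard, (O3) shows that $P_0$ is a multiple of $z^\xi$, or a M\"obius transform of $z^\xi$ if $d_+=d_-=1$. The coefficients depend smoothly on $\nu$.
\end{rmk}

\begin{lemma}\label{lem:homeo}
Let $O$ be singular, $x=\Phi(O)$ and $P=(u^\nu)^\xi$. Then $P=z^\xi$ on the exceptional orbits near $O$. Moreover, $(\Phi,P)$ induces a homeomorphism
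\begin{enumerate}[leftmargin=*]
\item from a neighborhood of $O$ in $M/T$ onto a neighborhood of $(x,0)$ in $\Delta\times\C$, if $O$ is exceptional;
\item from $\Phi^{-1}(\Omega\smallsetminus\Delta_\sh)/T$ onto $(\Omega\smallsetminus\Delta_\sh)\times\PP^1$, for a neighborhood $\Omega$ of $x$ in $\Delta$, if $O$ is short.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $O$ is exceptional. Both $P$ and $z^\xi$ vanish on nearby exceptional orbits. We may choose the coordinates $z$ so that $u^{0,0}$ is complex linear, hence diagonal. On $\Phi^{-1}(x)$ the vector $(|z_j|^2)_j$ is a multiple of $\xi$, so there $P=cz^\xi(1+O(|z|))$ with $c\neq0$. Thus, for small $\varepsilon$, $P$ has winding number one on the circle $|z^\xi|=\varepsilon$ in $M_x$, and hence in $M_y$ for $y$ near $x$. So $P$ maps the discs bounded by these circles with degree one over a fixed small disc around $0$.

Suppose that $O$ is short. On each nearby reduced sphere, $P_s$ is a homotopy from $P$ to a M\"obius transform of $z^\xi$, so $P$ has degree one. If there are exceptional orbits nearby, then $d_+\geq2$ and $P_0$ is a multiple of $z^\xi$. On such an orbit $P_s\in\{0,\infty\}$ for all $s$, whence $P=z^\xi$ there.

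In both cases, on each disc or sphere $P$ is an orientation preserving local diffeomorphism away from at most two exceptional orbits, where it takes distinct values. So every other value in the given range has exactly one preimage. The value at an exceptional orbit cannot also be taken at a regular one, since some nearby value would then be taken twice. Thus $(\Phi,P)$ is a proper continuous bijection onto the stated set.
\end{proof}

\begin{definition}\label{def:equiv}
Let $P$ be a monomial near a singular orbit $O$. A value $v\in\{0,\infty\}$ is {\em marked} at $O$ if $O$ lies in the closure of the set of exceptional orbits on which $P=v$. A function $f$ is {\em equivalent} to $P$ at $O$ if $f=\varphi(\Phi,P)$ near $O$, where $\varphi$ is smooth and
\begin{itemize}[leftmargin=*]
\item each $\varphi(y,\cdot)$ is a holomorphic embedding of a neighborhood of $P(O)$ into $\PP^1$ if $O$ is exceptional, and a M\"obius transformation if $O$ is short;
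\item $\varphi(y,v)$ is independent of $y$ for each marked value $v$.
\end{itemize}
\end{definition}

For $P=(u^\nu)^\xi$, the value $0$ is marked exactly when $d_+\geq2$, and $\infty$ exactly when $d_-\geq2$.

\begin{lemma}\label{lem:recognize}
Let $f$ be an invariant $\PP^1$-valued function defined near an orbit $O$, off $M_\sh$. Assume one of the following:
\begin{itemize}[leftmargin=*]
\item $O$ is regular, and $(\Phi,f)$ is a local diffeomorphism on $M/T$ preserving the orientation of the reduced spaces;
\item $O$ is singular, and $f$ is equivalent at $O$ to a monomial $P=w^\rho$.
\end{itemize}
Then some M\"obius transform of $f$ is a monomial near $O$.
\end{lemma}

\begin{proof}
In each case we apply a M\"obius transformation to $f$ and exhibit charts $w^y$ for Lemma \ref{lem:parameters}.

If $O$ is regular, write $f=\varphi(\Phi,z_0)$ with $\varphi$ finite. An area form is K\"ahler for any complex structure inducing its orientation, so $(\varphi(y,z_0),z_1,\dots,z_r)$ is a slice chart. Take the charts of Lemma \ref{lem:slice}.

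If $O$ is exceptional, we can arrange that $P(O)=0$ and $f=Pe^{\psi(\Phi,P)}$, with $\psi$ holomorphic in the second variable. Multiply one coordinate $w_j$ with $\rho_j\neq0$ by $e^{\psi(y,P)/\rho_j}$. This gives a chart, since $dP=0$ along $O$.

If $O$ is short, write $P=P_+/P_-$ by separating positive and negative exponents. We can arrange that $f=(aP_++bP_-)/(cP_++dP_-)$, where the matrix of coefficients is a smooth function of $y=\Phi$ and is the identity at $\Phi(O)$. If $0$ is marked, then $b=0$, and we multiply a coordinate in $P_+$ that vanishes on $O$ by a suitable root of $a(y)$. Otherwise $P_+=w_je$, where $e$ is a product of coordinates that do not vanish on $O$, and we replace $w_j$ by $(a(y)P_++b(y)P_-)/e$. We treat $P_-$ in the same way. This is an equivariant holomorphic change of coordinates for $y$ near $\Phi(O)$.
\end{proof}

\subsection{A coherent choice of monomials}
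Let $Z\subset M/T$ be the compact set of singular orbits. Definition \ref{def:equiv} gives an equivalence relation on monomials, and equivalence at an orbit implies equivalence at nearby singular orbits. So the equivalence classes are the stalks of a sheaf of sets $\mathcal P$ on $Z$. We use repeatedly that a section of a sheaf over a closed subset of a metrizable space extends to a neighborhood.

\begin{proposition}\label{prop:section}
The sheaf $\mathcal P$ has a global section.
\end{proposition}

\begin{proof}
Fix the model at a singular orbit, and let $O_\nu$ be the orbit of $[1,0,\nu]$. We first deform any monomial $P=(u^\nu)^\xi$ near some $O_{\nu_0}$ to one equivalent to $z^\xi$, in a way that respects equivalence.

The first stage is \eqref{eq:scale}. Let $P'=(u'^\nu)^\xi$ be equivalent to $P$. Write $P'=\varphi(\mu,\nu,P)$, where $\mu=\frac12\sum|z_j|^2\alpha_j$. By Lemma \ref{lem:homeo}, $\varphi$ fixes the marked values. With $d=d_+-d_-$ we have
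\[
P'_s=\varphi_s(\mu,\nu,P_s),\qquad\varphi_s(\mu,\nu,\zeta)=s^{-d}\varphi(s^2\mu,\nu,s^d\zeta).
\]
If $d>0$, then $0$ is marked, so $\varphi$ is divisible by $\zeta$ and $\varphi_0$ is linear in $\zeta$. In all cases, $\varphi_s$ is a smooth family of equivalences for $0\le s\le1$.

The structure $J_\nu$ depends only on the class of $P$. For short orbits this is Remark \ref{rmk:unique}. For exceptional orbits $d>0$, so the class determines the polynomial $(u^{\nu,0})^\xi$ up to a scalar. Hence it determines, up to scalars, the linear factors $u_j^{\nu,0}$ with $\xi_j>0$. On their common kernel the weights are linearly independent, so $J_\nu$ is determined there by Remark \ref{rmk:unique}. On the symplectic complement, $J_\nu$ is determined by these factors.

Let $J_{\rm st}$ be the standard structure on $V$ and put $G_\nu=(-J_{\rm st}J_\nu)^{1/2}$. This is a complex linear map $(V,J_\nu)\to(V,J_{\rm st})$. Its real powers are symplectic and $H$-equivariant, and so preserve $\mu$. The second stage of the deformation is $u^{\nu,0}\circ G_\nu^{-s}$, $0\le s\le1$. It preserves the relation $P_0'=\varphi_0(\mu,\nu,P_0)$. By Remark \ref{rmk:unique} it ends at a monomial equivalent to $z^\xi$. Concatenate the two stages smoothly, with parameter $\tau\in[0,1]$, starting from $P$ at $\tau=0$.

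Now let $\mathfrak s$ be a section of $\mathcal P$ near a closed set $C\subset Z$, and let $K$ be a compact ball of orbits $O_\nu$ in the model. Choose a smooth function $\tau(\nu)$ that is $0$ near $C\cap K$, and is $1$ outside a compact set of values $\nu$ for which $\mathfrak s$ is defined at $O_\nu$. Deform each local representative $u^\nu$ of $\mathfrak s$ up to time $\tau(\nu)$. The results define monomials by Lemma \ref{lem:slice}, and by the above their classes do not depend on the representatives. Together with the class of $z^\xi$ where $\tau\equiv1$, they form a section over $K$ that agrees with $\mathfrak s$ on $C\cap K$. So $\mathfrak s|_C$ extends to $C\cup K$.

Finally, list the finitely many stabilizers so that each comes before its proper subgroups. Let $Z_k\subset Z$ be the closed set of orbits whose stabilizer is among the first $k$. A section over $Z_{k-1}$ extends to a closed neighborhood $C$ of $Z_{k-1}$ in $Z_k$. By (O3), the rest of $Z_k$ is covered by finitely many balls $K$ as above. The result follows by induction.
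\end{proof}

\section{Invariant K\"ahler structures on complexity one spaces}\label{sec:kahler}

The aim of this section is to prove the following criterion.

\begin{theorem}\label{thm:criterion}
Let $\comp$ be a closed complexity one space. Suppose that $f:M\smallsetminus M_\sh\to\PP^1$ is an invariant map such that
\begin{enumerate}[leftmargin=*]
\item $(\Phi,f)$ induces a homeomorphism $(M\smallsetminus M_\sh)/T\to(\Delta\smallsetminus\Delta_\sh)\times\PP^1$;
\item near each orbit of $M$, some M\"obius transform of $f$ is a monomial.
\end{enumerate}
Then $M$ has an invariant integrable complex structure compatible with $\omega$.
\end{theorem}

Call a chart {\em adapted} if its monomial is a M\"obius transform of $f$. On $\Delta\times\PP^1$, with coordinates $(x,\zeta)$, let $\mathcal E$ be the sheaf of smooth functions that are holomorphic in $\zeta$. Let $\mathcal H$ be the sheaf of matrices that are locally of the form $\Hess_xh$ with $h\in\mathcal E$. Equivalently, the entries $A_{ac}$ lie in $\mathcal E$, and both $A_{ac}$ and $\partial A_{ac}/\partial x_e$ are symmetric in their indices.

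\begin{lemma}\label{lem:vanish}
$H^1(\Delta\times\PP^1,\mathcal H)=0$.
\end{lemma}

\begin{proof}
Let $q$ be the projection to $\PP^1$. The kernel of $\Hess_x:\mathcal E\to\mathcal H$ consists of the functions that are affine in $x$, so it is a sum of copies of $q^{-1}\mathcal O_{\PP^1}$. Since $\Delta$ is compact and contractible, $H^2(q^{-1}\mathcal O_{\PP^1})=H^2(\PP^1,\mathcal O)=0$. Moreover $H^1(\mathcal E)=0$, by the fiberwise Dolbeault resolution and the solvability of the $\bar\partial$-equation on $\PP^1$ with smooth parameters. The long exact sequence gives the claim.
\end{proof}

Let $w$ be an adapted chart with bundle of $(1,0)$-forms $\Lambda$, and let $h\in\mathcal E$. Then
\begin{equation}\label{eq:exact}
S_{\Hess_xh}\Lambda\ \text{ is spanned by the differentials of }\ e^{i\nabla_xh(\Phi,f)}w .
\end{equation}
Indeed, by \eqref{eq:gauge} these differentials are non-zero multiples of the forms $S_{\Hess_xh}(dw_j+dw_j(Y)\,df)$, where $Y=\sum_a(\partial_\zeta\partial_{x_a}h)X_a$. The map $\theta\mapsto\theta+\theta(Y)\,df$ is an automorphism of $\Lambda$, because $df\in\Lambda$ and $df(Y)=0$. If $h$ does not depend on $\zeta$, then \eqref{eq:exact} holds at short orbits too.

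Call an open set $W\subset\Delta\times\PP^1$ {\em saturated} if it contains every fiber over $\Delta_\sh$ that it meets. It then corresponds to an invariant open set $U_W\subset M$, consisting of $(\Phi,f)^{-1}(W)$ and the short orbits whose fibers lie in $W$. A section of $\mathcal H$ over $W$ is independent of $\zeta$ near those fibers, and so defines a smooth matrix-valued function on $U_W$.

\begin{lemma}\label{lem:compare}
Let $\Lambda$ and $\Lambda'$ come from adapted charts $w$ and $w'$ on $U_W$. There is a unique $A\in\mathcal H(W)$ with $\Lambda'=S_A\Lambda$.
\end{lemma}

\begin{proof}
At a point with finite stabilizer, the $d\Phi_a$ are independent and $\beta:\Lambda\to\C^{n-1}$ is onto. The span of the $d\Phi_a$ meets $\Lambda'$ trivially, because $b$ vanishes on it. So the condition $S_A\Lambda\subset\Lambda'$ is a linear system for $A$ with injective linear part and continuous coefficients. Hence $A$ is unique, and it is bounded near any such point wherever it exists. These points are dense, so it remains to construct $A$ near each orbit $O$.

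We use the following consequence of Taylor's formula and Borel's lemma.
\begin{itemize}
\item[($*$)] A smooth function $u$ is a smooth multiple of the coordinate $w_j$ if and only if $\partial^ku/\partial\bar w_j^k=0$ on $\{w_j=0\}$ for all $k\geq0$.
\end{itemize}

{\em Regular orbits.} We may assume that $f$ is finite near $O$. After monomial changes of coordinates and a M\"obius transformation, the charts take the form $(f,w_1,\dots,w_{n-1})$ and $(f,w'_1,\dots,w'_{n-1})$, where $w_j$ and $w'_j$ have the same weight $\chi_j$, and the $\chi_j$ are a basis of the weight lattice. The circle that rotates $w_j$ alone acts on $\partial^kw'_j/\partial\bar w_j^k$ with weight $k+1$. So $w_j$ divides $w'_j$ by ($*$), and conversely. Thus $w'_j=e^{i\langle\chi_j,g\rangle}w_j$, where $g$ is a smooth function of $(x,\zeta)=(\Phi,f)$ by (O2).

Since $\{f,w_j\}=\{f,w'_j\}=0$ and $\{f,\bar f\}\neq0$, the function $g$ is holomorphic in $\zeta$. The equations $\{w_j,w_k\}=\{w'_j,w'_k\}=0$ then say that $\partial g_a/\partial x_c$ is symmetric. So $g=\nabla_xh$ with $h\in\mathcal E$, and $A=\Hess_xh$ works by \eqref{eq:exact}.

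{\em Exceptional orbits.} Say $f(O)=0$. Nearby orbits with $f\neq0$ are regular, so $A$ is defined for $\zeta\neq0$. If $x$ is a regular value of $\Phi$, then $A(x,\cdot)$ is bounded near $0$ by the first paragraph, and so equals its Cauchy integral over a fixed small circle. Regular values are dense, so this equality holds for all $x$. The Cauchy integral extends $A$ smoothly across $\zeta=0$, and the required identities persist by continuity.

{\em Short orbits.} Let $\Omega$ be a small convex neighborhood of $\Phi(O)$ in $\Delta$. We have constructed $A$ on $(\Omega\smallsetminus\Delta_\sh)\times\PP^1$, where it is independent of $\zeta$. Write $A=\Hess h$ on the interior of $\Omega$. Then $h$ extends smoothly to $\Omega\smallsetminus\Delta_\sh$, and we must extend it to $\Omega$.

After a monomial change of coordinates, $w$ and $w'$ have the same weights. Put $e_j=e^{i\langle\chi_j,\nabla h(\Phi)\rangle}$. By \eqref{eq:exact}, $e_jw_j$ is holomorphic in the chart $w'$ off $M_\sh$. Since $M_\sh$ is analytic of codimension two, $e_jw_j$ extends holomorphically, hence smoothly. The extension satisfies the condition in ($*$) on a dense subset of $\{w_j=0\}$, so $e_j$ extends smoothly. Exchanging the two charts shows that $1/e_j$ does too. Therefore $\nabla h\circ\Phi$ extends smoothly across $M_\sh$.

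In the model \eqref{eq:model}, $\nabla h\circ\Phi$ depends only on the $|z_j|^2$ and $\nu$, so it is a smooth function of these variables \cite{schwarz}. In the same variables $\Phi$ is affine, has surjective differential, and is proper. Hence every derivative of $\nabla h$ on the interior of $\Delta$ is bounded near $\Phi(O)$. So $h$ is smooth there, and $\Lambda'=S_A\Lambda$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Cover $\Delta\times\PP^1$ by saturated open sets $W_k$ such that $U_{W_k}$ carries an adapted chart, with bundle $\Lambda_k$. By Lemma \ref{lem:compare}, $\Lambda_l=S_{A_{kl}}\Lambda_k$ for a \v Cech cocycle $(A_{kl})$ with values in $\mathcal H$. By Lemma \ref{lem:vanish}, $A_{kl}=A_k-A_l$ with $A_k\in\mathcal H(W_k)$. So the bundles $S_{A_k}\Lambda_k$ glue to an invariant bundle $\Lambda$ on $M$, on which the bracket vanishes.

A non-zero $\theta\in\Lambda$ with $\beta(\theta)=0$ lies in some $\Lambda_k$, so $b(\theta)>0$. By Lemma \ref{lem:shear}, $b$ is positive definite on $S_{-iR}\Lambda$ for large $R$. Since $A_k-iR\,\mathrm{Id}$ is a section of $\mathcal H$, this bundle is locally spanned by exact forms, by \eqref{eq:exact}. It defines the required complex structure.
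\end{proof}

\section{Monotonicity and the proof of the main result}\label{sec:proof}

From now on $\comp$ is positive monotone and normalized.

\subsection{Complexity one}
We construct a map $f$ as in Theorem \ref{thm:criterion}. Fix a global section $\mathfrak s$ of $\mathcal P$, as given by Proposition \ref{prop:section}.

First we replace each short orbit by a sphere. For each short orbit, choose a monomial $P$ and a set $\Omega$ as in Lemma \ref{lem:homeo}, such that $P$ represents $\mathfrak s$ at all singular orbits over $\Omega$. Attach $\Omega\times\PP^1$ to $(M\smallsetminus M_\sh)/T$ by means of $(\Phi,P)$. Over $\Delta_\sh$, identify these pieces with each other by the M\"obius transformations of Definition \ref{def:equiv}. We obtain a Hausdorff space $B$ with a proper map to $\Delta$.

The space $B$ has local coordinates with values in $\Delta\times\PP^1$. They are given by (O2) near regular orbits, and elsewhere by $(\Phi,P)$ with $P$ representing $\mathfrak s$. The transition maps are smooth. They are fiberwise holomorphic near the closed set formed by the exceptional orbits and the fibers over $\Delta_\sh$. So we get a fiberwise complex structure near that set, and we extend it to $B$ by a partition of unity.

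Since $M$ is simply connected \cite{ss}, the fibers of $B$ are spheres by Theorem \ref{thm:standard}. Parallel transport along rays, for any connection, trivializes $B$ smoothly. By uniformization with parameters \cite{ab}, we may then identify $B$ with $\Delta\times\PP^1$, smoothly and fiberwise holomorphically. Let $f_0:M\smallsetminus M_\sh\to\PP^1$ be the resulting map.

Let $\Sigma\subset B$ be the closure of the set of exceptional orbits. Over a point of $\Delta_\sh$ it consists of the marked values, so it has at most two points there. Near any of its points, $\Sigma$ is contained in the set where a representative $P$ of $\mathfrak s$ takes the corresponding marked value. This set is the graph of a smooth function on an open subset of $\Delta$. By Definition \ref{def:equiv}, the germ of this graph does not depend on $P$.

The next lemma is the key consequence of monotonicity.

\begin{lemma}\label{lem:star}
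The set $\Sigma$ is a finite disjoint union of compact sets $\Sigma_p$. Each $\Sigma_p$ projects injectively onto a set $\Delta_p\subset\Delta$ that is star-shaped about $0$.
\end{lemma}

\begin{proof}
Take a point of $\Sigma$ over $x$. We claim that the path $s\mapsto(1-s)x$ has a lift to $\Sigma$ starting at that point, for small $s\geq0$. Work in the model at the corresponding orbit. Replacing $\xi$ by $-\xi$ if necessary, the marked value is $0$, so the positive exponents have sum at least $2$. Let $\xi_{\max}$ be the largest exponent. By \eqref{eq:sum}, $-x=\sum\alpha_j+\nu_0$ with $\nu_0\in\fh^0$. Consider the orbits given by
\[
\tfrac12|z_j|^2=s\Big(1-\frac{\xi_j}{\xi_{\max}}\Big),\qquad\nu=s\nu_0 .
\]
Since $\sum\xi_j\alpha_j=0$, they lie over $(1-s)x$. For $s>0$ the vanishing coordinates are those with $\xi_j=\xi_{\max}$. The sum of their exponents is at least $2$, because either $\xi_{\max}\geq2$ or all positive exponents equal $1$. By (O1) these orbits are exceptional, with $z^\xi=0$. By Lemma \ref{lem:homeo} they tend to the given point of $B$ as $s\to0$. This proves the claim.

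Each point of $\Sigma$ has a neighborhood $N$ in $\Sigma$ that lies in a continuous graph over an open set $\Omega\subset\Delta$, and is open and closed in $\Sigma|_\Omega$. A path in $\Sigma$ that starts in $N$ stays in $N$ as long as its projection stays in $\Omega$. Hence two lifts of a path that agree at one time agree at all times. By the claim and compactness of $\Sigma$, the lift of $(1-s)x$ exists for all $s\in[0,1]$. Covering it by finitely many sets $N$ shows that its endpoint is a locally constant function of its starting point.

The fiber of $\Sigma$ over $0$ is finite. For $(0,p)$ in this fiber, let $\Sigma_p$ be the set of points whose lift ends at $(0,p)$. It is compact, and its projection is star-shaped. It projects injectively by uniqueness of lifts.
\end{proof}

The germs of graphs along $\Sigma_p$ therefore glue to the graph of a smooth $\PP^1$-valued function $\sigma_p$, defined near $\Delta_p$, with $\sigma_p(0)=p$.

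\begin{lemma}\label{lem:straighten}
There is a smooth family $\psi_x$, $x\in\Delta$, of orientation preserving diffeomorphisms of $\PP^1$ such that
\begin{enumerate}[leftmargin=*]
\item $\psi_x(\sigma_p(x))=p$ for $x$ near $\Delta_p$;
\item $\psi_x(\zeta)$ is holomorphic in $\zeta$ for $(x,\zeta)$ near $\Sigma$;
\item $\psi_x$ is a M\"obius transformation for $x$ near $\Delta_\sh$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_p$ be the closed $\varepsilon$-neighborhood of $\Delta_p$ in $\Delta$, which is star-shaped. For small $\varepsilon$ the graphs of the $\sigma_p|_{K_p}$ are disjoint. Moreover, each point of some neighborhood $\Omega$ of $\Delta_\sh$ lies in at most two of the $K_p$.

Choose a connection on $\Delta\times\PP^1\to\Delta$ for which these graphs are horizontal, and whose vector fields are fiberwise holomorphic near them. Such connections exist locally over $\Delta$, and can be patched by a partition of unity on $\Delta$. Parallel transport from $x$ to $0$ along the ray gives a family $\psi'_x$ satisfying (1) and (2).

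Pull back the standard complex structure by $\psi'_x$. Multiply its Beltrami coefficient by a cut-off function of $x$ that is $0$ near $\Delta_\sh$ and $1$ outside a compact subset of $\Omega$. The resulting complex structures $j_x$ are standard near $\Sigma$, for $x$ near $\Delta_\sh$, and for $x=0$.

Now choose a connection that preserves $j$ and for which the graphs are horizontal. Again it suffices to do so locally over $\Delta$. Where the cut-off function is identically $1$, use the trivialization $\psi'$. Over $\Omega$, use a local uniformization of the family $j_x$ in which the graphs, at most two in number, are constant. Radial parallel transport gives biholomorphisms $\psi_x:(\PP^1,j_x)\to(\PP^1,j_0)$ with all three properties.
\end{proof}

\begin{proof}[Proof of part {\rm(A)} of the Main Result]
Put $f(m)=\psi_{\Phi(m)}(f_0(m))$. Condition (1) of Theorem \ref{thm:criterion} holds by construction. By Lemma \ref{lem:straighten}, $f$ is equivalent at each singular orbit to a monomial representing $\mathfrak s$. At regular orbits, $(\Phi,f)$ is a local diffeomorphism preserving the orientation of the reduced spaces. So condition (2) holds by Lemma \ref{lem:recognize}, and we obtain $J$. Since $2\pi c_1=[\omega]$ is a K\"ahler class, $(M,J)$ is Fano by Kodaira's embedding theorem. Since $M$ is compact, the vector fields $X_a$ and $JX_a$ generate a holomorphic action of the complexified torus.
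\end{proof}

\subsection{Complexity two}
Now the reduced space $X$ at a regular value is a closed symplectic $4$-orbifold with abelian isotropy groups. An {\em isotropy surface} is the closure of a connected two-dimensional isotropy stratum of $X$. We write $c_1(X)$ for the orbifold first Chern class, and identify surfaces with their Poincar\'e duals.

\begin{lemma}\label{lem:reduced}
There is a regular value whose reduced space $(X,\omega_X)$ satisfies $c_1(X)^2>0$, $c_1(X)\cdot[\omega_X]>0$, and $c_1(X)\cdot D\geq0$ for each isotropy surface $D$.
\end{lemma}

\begin{proof}
The critical values lie in finitely many hyperplanes. So there is $x\in\Delta$ such that $sx$ is regular for all $0<s\le1$. The corresponding level sets are equivariantly diffeomorphic, and we obtain a path of symplectic forms $\omega_s$ on one orbifold $X$.

On $\Phi^{-1}(sx)$, the equivariant class of $(\omega,\Phi)$ restricts to $[\omega_s]+se$ for a fixed class $e\in H^2(X;\R)$ (cf.\ \cite{dh}). The class $c_1^T(M)$ restricts to $c_1(X)$, because there $TM$ is the sum of the pullback of $TX$ and a trivial bundle. By normalization,
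\[
2\pi c_1(X)=\lim_{s\to0}[\omega_s].
\]
Isotropy surfaces are symplectic for every $\omega_s$, so $c_1(X)\cdot D\geq0$.

Recall that $0$ is an interior point of $\Delta$ and that $\Phi$ is open onto $\Delta$. So the weights at an orbit in $\Phi^{-1}(0)$ span $\fh^*$ positively, and satisfy a relation with all coefficients positive. By \eqref{eq:model}, $\Phi^{-1}(0)$ contains a free orbit. Near it $\Phi$ is a submersion, so the volume of $\omega_s$ is bounded away from zero as $s\to0$. Hence $c_1(X)^2>0$, and $c_1(X)\cdot[\omega_s]>0$ for small $s$.
\end{proof}

The following resolution is of a standard kind (cf.\ \cite{lp,chen}). We recall the construction in order to bound the coefficients.

\begin{lemma}\label{lem:resolve}
There are a closed symplectic $4$-manifold $(S,\omega_S)$, a map $\varpi:S\to X$ that collapses disjoint chains of spheres to points and is otherwise bijective, and connected embedded symplectic surfaces $D_i\subset S$, such that
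\begin{enumerate}[leftmargin=*]
\item each $D_i$ is collapsed or is mapped onto an isotropy surface, and $D_i\cdot D_j\geq0$ for $i\neq j$;
\item $[\omega_S]-\varpi^*[\omega_X]$ is a combination of the collapsed $D_i$;
\item $c_1(S)=\varpi^*c_1(X)+\sum a_iD_i$ with $0\le a_i<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a point a {\em corner} if its isotropy group $\Gamma$ fixes no line. There are finitely many corners. Around each one choose a Darboux chart $\C^2/\Gamma$ with $\Gamma\subset(S^1)^2$. An isotropy surface meets such a chart in a coordinate axis. It cannot contain both axes, since their stabilizers are different subgroups of $T$.

By the symplectic neighborhood theorem, relative to these charts, each isotropy surface has a neighborhood with a Hamiltonian circle action that rotates the normal fibers $\C/\Z_m$ and is standard near the corners. Away from the corners, replace each fiber by $\C$ through the map $\varrho e^{i\vartheta}\mapsto m^{-1/2}\varrho e^{im\vartheta}$. The symplectic form extends smoothly, as in a symplectic cut.

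A corner chart is a toric orbifold whose moment image is a quadrant, and there this operation forgets the labels of the two edges \cite{lt}. Let $N\supset\Z^2$ be the lattice with $N/\Z^2=\Gamma$. Consider the convex hull of the non-zero points of $N$ in the positive quadrant, and let
\[
v_0=(1/m,0),\ v_1,\ \dots,\ v_l,\ v_{l+1}=(0,1/m')
\]
be the points of $N$ on its compact edges. Consecutive $v_j$ are bases of $N$. Truncate the moment image close to its vertex by edges with normals $v_1,\dots,v_l$, and insert the corresponding smooth toric manifold. This defines $S$, and near a corner $\varpi$ is modeled on the minimal toric resolution. Properties (1) and (2) follow.

Away from the $D_i$ the canonical bundles of $S$ and $X$ are identified. So $-a_i$ is the order along $D_i$ of the local generator $dz_1\wedge dz_2$ of the orbifold canonical bundle. For an isotropy surface this gives $a_i=1-1/m$. For the sphere with normal $v_j=(v',v'')$ it gives $a_i=1-v'-v''$. This lies in $[0,1)$, because $v_j$ is a non-zero point of the triangle with vertices $0$, $v_0$, $v_{l+1}$.
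\end{proof}

\begin{lemma}\label{lem:rational}
Let $(S,\omega_S)$ be a closed connected symplectic $4$-manifold. Let $D_i$ be connected embedded symplectic surfaces with $D_i\cdot D_j\geq0$ for $i\neq j$, and let $a_i\in[0,1)$. Suppose that $\kappa=c_1-\sum a_iD_i$ satisfies $\kappa^2>0$, $\kappa\cdot[\omega_S]>0$ and $\kappa\cdot D_i\geq0$ for all $i$. Then $S$ is a rational surface.
\end{lemma}

\begin{proof}
We have $c_1\cdot[\omega_S]>0$. By a theorem of Liu \cite{liu} and Ohta--Ono \cite{oo}, this implies that $S$ is a symplectic blow-up of $\PP^2$ or of an $S^2$-bundle over a surface, at $k\geq0$ points. Suppose that the latter holds with a base of genus $g\geq1$. Then $b^+=1$ and $c_1^2=8(1-g)-k$.

Let $F$ be the fiber class and $E_1,\dots,E_k$ the exceptional classes. The classes $F-E_j$ are also represented by symplectic exceptional spheres \cite{mcduff}. Replacing $E_j$ by $F-E_j$ where necessary, we may assume that $0<\omega_S(E_j)\le\frac12\omega_S(F)$. We still have
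\[
E_j\cdot E_l=-\delta_{jl},\qquad F\cdot E_j=F^2=0,\qquad c_1\cdot E_j=1,\qquad c_1\cdot F=2 .
\]

If $D_i\cdot F\neq0$, then $D_i$ maps to the base with non-zero degree, so it has positive genus. By adjunction $c_1\cdot D_i\le D_i^2$, and thus $0\le\kappa\cdot D_i\le(1-a_i)D_i^2$. So $D_i$ lies in the closure of the forward cone $\{Q: Q^2>0,\ Q\cdot[\omega_S]>0\}$. This cone is convex because $b^+=1$, and it contains $\kappa$. Therefore
\[
L=\kappa+\sum_{D_i\cdot F\neq0}a_iD_i=c_1-\sum_{D_i\cdot F=0}a_iD_i
\]
has positive square.

If $D_i\cdot F=0$, then $D_i=n_iF+\sum_jm_jE_j$ with integer coefficients. Adjunction gives $n_i+\sum_j\frac12m_j(m_j+1)\le1$, so the positive $m_j$ have sum at most $1-n_i$. Hence
\[
0<\omega_S(D_i)\le\big(n_i+\tfrac12(1-n_i)\big)\,\omega_S(F),
\]
which forces $n_i\geq0$.

The projection of $L$ to the orthogonal complement of the $E_j$ is therefore $c_1+\sum E_j-cF$, with $c=\sum a_in_i\geq0$. This projection does not decrease squares, so
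\[
0<L^2\le\Big(c_1+\sum_jE_j-cF\Big)^2=8(1-g)-4c\le0 .
\]
This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of part {\rm(B)} of the Main Result]
Take $X$ as in Lemma \ref{lem:reduced} and $S$ as in Lemma \ref{lem:resolve}. The class $\kappa=\varpi^*c_1(X)$ vanishes on the collapsed spheres, and so satisfies the hypotheses of Lemma \ref{lem:rational}. Thus $S$ is rational. Collapsing negative definite chains of spheres changes neither $\pi_1$ nor $b^+$. So the underlying space of $X$ is simply connected and $b^+(X)=1$. By Theorem \ref{thm:standard}, $M$ is simply connected.

By a theorem of Meinrenken and Sjamaar \cite{ms}, the arithmetic genus is invariant under symplectic reduction: the Todd genus of $M$ equals the index of the operator $\bar\partial+\bar\partial^*:\Omega^{0,0}\oplus\Omega^{0,2}\to\Omega^{0,1}$ on the orbifold $X$. As a real operator, this has the same symbol, up to bundle isomorphisms, as $d+d^*:\Omega^0\oplus\Omega^+\to\Omega^1$. Its complex index is therefore $\frac12\big(1-b_1(X)+b^+(X)\big)=1$.
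\end{proof}

\end{document}
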